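\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Prime actions of free groups with infinite naive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every countable non-abelian free group has a free, uniformly
mixing, prime action. Its naive entropy is infinite, although it is disjoint
from all Bernoulli shifts and all factors of all its self-joinings have zero
Rokhlin entropy. Thus Sinai's factor theorem fails for naive entropy, and
Bowen's problem on the equivalence of five notions of zero entropy has a
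negative answer. The actions are Poisson suspensions, and the proof rests on
the separation of their chaoses.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that positive naive entropy does not
force an action of a non-amenable group to have a Bernoulli factor. For every
free group of rank $2\le d\le\infty$, we construct a free mixing action in
which each non-trivial finite partition has positive naive entropy, and which
has no non-trivial proper factor at all. Even its self-joinings are disjoint
from Bernoulli shifts (Theorem~\ref{thm:free}). This settles a problem of
Bowen \cite[\S1.1]{BowZero}.

Our actions are Poisson suspensions. Parreau and Roy \cite{PR} obtained prime
transformations from the following principle: a factor which respects the
chaos decomposition must be visible in the first chaos. For a single
transformation, separating the chaoses spectrally forces singular spectrum,
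hence zero entropy. We shall see that for a free group it is compatible with
the strongest form of positive naive entropy.

In the rest of this introduction we state the problem and review what was
known. Section~2 gathers the facts on Poisson measures that we need.
Section~3 introduces two properties of infinite measure preserving actions.
In Section~4 we prove the main result for suspensions of actions having both
properties, and we describe their isomorphisms, self-joinings and
disjointness. Section~5 constructs such actions for free groups.

\subsection{On the entropy of actions of countable groups}

Let $\Gamma$ be a countably infinite group, acting by measure preserving
transformations on a standard probability space. The action is \emph{prime}
if its only invariant sub-$\sigma$-algebras are, modulo null sets, the trivial
one and the full one. A \emph{self-joining} is an invariant coupling of
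finitely or countably many copies of the action.

For a finite partition $\alpha$ and a non-empty finite set $F\subset\Gamma$,
put $\alpha^F=\bigvee_{g\in F}g^{-1}\alpha$. The \emph{naive entropy} of
$\alpha$ is
\[
h^{\mathrm{nv}}(\alpha)=\inf_F\frac{H(\alpha^F)}{|F|},
\]
and that of the action is $\sup_\alpha h^{\mathrm{nv}}(\alpha)$. For amenable
groups this is the Kolmogorov--Sinai entropy. For non-amenable groups, Bowen
observed that the naive entropy of an action is $0$ or $\infty$ (see
\cite{Bur} or \cite[Theorem 2.13]{BowSurvey}).

\begin{defn}
A set $F\subset\Gamma$ is \emph{$K$-separated} if $hg^{-1}\notin K$ for all
distinct $g,h\in F$. An action is \emph{uniformly mixing} if, for every finite
partition $\alpha$ and every $\varepsilon>0$, there is a finite set
$K\subset\Gamma$ such that
\[
H(\alpha^F)\ge\bigl(H(\alpha)-\varepsilon\bigr)|F|
\]
for all finite $K$-separated sets $F$.
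\end{defn}

Taking sets $F$ of a fixed size and using Pinsker's inequality, one sees that
uniform mixing implies mixing of all orders.

The \emph{Rokhlin entropy} of an ergodic action is the infimum of the Shannon
entropies of its countable generating partitions. For a non-ergodic action it
is defined relative to the invariant $\sigma$-algebra, and it equals the
integral of the entropies of the ergodic components \cite{AS}. We shall use
Seward's extension of Sinai's theorem.

\begin{thm*}[Seward {\cite[Theorem 1.1]{SewSinai}}]
A free ergodic action of positive Rokhlin entropy factors onto a non-trivial
Bernoulli shift.
\end{thm*}

Rokhlin entropy can increase under factor maps. For this reason Bowen
\cite[\S1.1]{BowZero} considered five stronger ways for an action to have zero
entropy:
\begin{enumerate}
\item[(Z1)] all its essentially free factors have zero Rokhlin entropy;
\item[(Z2)] it is disjoint from every Bernoulli shift;
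\item[(Z3)] it is disjoint from every action of completely positive Rokhlin
entropy;
\item[(Z4)] all factors of all its self-joinings have zero Rokhlin entropy;
\item[(Z5)] its naive entropy is zero.
\end{enumerate}
These notions agree for amenable groups. Bowen proved that for sofic groups,
in particular for free groups,
\begin{equation}\label{eq:chain}
\text{(Z5)}\Rightarrow\text{(Z4)}\Rightarrow\text{(Z3)}
\Rightarrow\text{(Z2)}\Rightarrow\text{(Z1)},
\end{equation}
and he posed the problem of whether the five are equivalent. By Seward's
theorem, for free ergodic actions of sofic groups, the implication
(Z1)$\Rightarrow$(Z5) is Sinai's theorem for naive entropy. Our examples show
that none of (Z1)--(Z4) implies (Z5).

\subsection{An overview of earlier work}

For amenable groups, Sinai's theorem is due to Ornstein and Weiss \cite{OW}.
In that setting a free action of completely positive entropy is uniformly
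mixing \cite{RW} and has countable Lebesgue spectrum \cite{DG}. Beyond
amenable groups, positive sofic or Rokhlin entropy still produces a part of
the regular representation in the Koopman representation
\cite{Hay,SewKoop}.

Actions with infinite naive entropy and zero Rokhlin entropy are known, since
a Bernoulli shift of a non-amenable group has an extension of zero Rokhlin
entropy \cite[Theorem 1.2]{BowZero}. Uniformly mixing actions without Lebesgue
spectrum are also known: the low temperature Ising chain on a free group is
one (see \cite{BowSurvey} for this example). Both kinds of examples have
Bernoulli factors, given in the second case by the products of neighbouring
spins. They therefore fail all of (Z1)--(Z5). In topological dynamics, Li and
Rong \cite{LR} and Liu \cite{Liu} showed that some consequences of positive
sofic entropy do not follow from positive naive entropy. We know of no earlier
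action with positive naive entropy and no Bernoulli factor.

Several ideas used below have a history. The primeness argument follows
\cite{PR}, and isomorphisms preserving the first chaos were studied by Roy
\cite{Roy}. Separating tensor powers by weak limits of a unitary operator is a
classical method, see Stepin \cite{Ste}. Vaes \cite[\S3]{Vaes} used scalar
weak limits to compute centralizers of Poisson suspensions of group actions.
Mixing rules out such limits, and we replace them by rescaled averages; for
related spectral work on rank-one transformations see Ryzhikov \cite{Ryz}.
Finally, Janvresse, Roy and de la Rue \cite{JRR} found Poisson suspensions of
$\mathbb Z$ whose ergodic self-joinings are all Poissonian.
Proposition~\ref{prop:joinings} is an analogue of their result, with a
different proof.

\section{Tools}

Throughout, $(X,\mu)$ is a standard Borel space with a non-atomic,
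$\sigma$-finite, infinite measure. The group $\Aut(X,\mu)$ of its measure
preserving automorphisms has the weak topology, in which $S_n\to S$ means that
$\mu(S_nA\triangle SA)\to0$ whenever $\mu(A)<\infty$. This group acts
diagonally on $X^k$, and we write $Sf=f\circ S^{-1}$ for the resulting
continuous unitary representation on $L^2(X^k)$. For $k=0$ this is the trivial
representation on $\mathbb C$.

\subsection{Poisson measure and Fock space}

Let $X^*$ be the space of counting measures $\nu$ on $X$, and put
$N(A)(\nu)=\nu(A)$. Under the \emph{Poisson measure} $\mu^*$, the variables
$N(A)$ attached to disjoint sets are independent, and $N(A)$ has the Poisson
law of mean $\mu(A)$. Almost every $\nu$ has no multiple points, so it can be
viewed as a subset of $X$. For $W\subset X$, we denote by $\mathcal F_W$ the
$\sigma$-algebra generated by the $N(A)$ with $A\subset W$.

The group $\Aut(X,\mu)$ acts on $(X^*,\mu^*)$ by push-forward. There is an
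orthogonal decomposition into \emph{chaoses}
\[
L^2(\mu^*)=\bigoplus_{k\ge0}H^k,
\]
where $H^k$ is equivariantly isomorphic to the space of symmetric functions in
$L^2(X^k)$ (see \cite{LP}). For $k=1$, the function $1_A$ corresponds to
$N(A)-\mu(A)$.

We call a unitary representation of $\Aut(X,\mu)$ a \emph{tensor
representation} if it embeds in a countable direct sum of representations
$L^2(X^k)$, $k\ge0$, repetitions being allowed. This class is closed under
finite tensor products, and it contains $L^2((t\mu)^*)$ for every $t\ge0$.

\begin{lem}\label{lem:scalar}
A bounded operator $V$ on $L^2(X)$ which commutes with $\Aut(X,\mu)$ is
scalar.
\end{lem}

\begin{proof}
Let $0<\mu(A)<\infty$. The function $V1_A$ is invariant under all
automorphisms preserving $A$, so it is constant on $A$ and on $X\setminus A$.
The latter set has infinite measure, whence $V1_A=c_A1_A$. If $A$ and $B$ are
disjoint, linearity gives $c_A=c_{A\cup B}=c_B$. Any two sets of finite
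measure are disjoint from a third one, so $c_A$ does not depend on $A$.
\end{proof}

\subsection{The theorem of Parreau and Roy}

\begin{thm}[{\cite[Theorem 1]{PR}}]\label{thm:PR}
Let $\Phi$ be the conditional expectation onto a sub-$\sigma$-algebra
$\mathcal C$ of $(X^*,\mu^*)$. If $\Phi H^k\subset H^k$ for all $k$ and
$\Phi H^1=\{0\}$, then $\mathcal C$ is trivial.
\end{thm}

No dynamics is involved in this statement. We recall its mechanism. Let
$F=\Phi F$ be a real element of $H^k$, $k\ge1$. Since $\Phi N(A)=\mu(A)$,
Mecke's formula gives
\[
\int_A\mathbb E\bigl[F(\nu+\delta_x)^2\bigr]\,d\mu(x)
=\mathbb E\bigl[F^2N(A)\bigr]=\mu(A)\,\mathbb E[F^2].
\]
So adding a point does not change the norm of $F$. But the increment
$F(\nu+\delta_x)-F(\nu)$ lies in $H^{k-1}$ and is thus orthogonal to $F$. It
must vanish for almost every $x$, and this forces $F=0$.

\subsection{Symmetric couplings}

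Given $(\nu_1,\dots,\nu_n)\in(X^*)^n$ and a non-empty set
$J\subset\{1,\dots,n\}$, let $\nu_J$ be the set of points which belong to
$\nu_i$ exactly when $i\in J$. The family $(\nu_J)_J$ determines
$(\nu_1,\dots,\nu_n)$. The next lemma is a form of de Finetti's theorem for
point processes (see \cite{Kal}), and we include a proof.

\begin{lem}\label{lem:finetti}
Let $\rho$ be a probability measure on $(X^*)^n$ with all marginals equal to
$\mu^*$. Assume that it is invariant and ergodic under the diagonal action of
$\Aut(X,\mu)$. Then the $\nu_J$ are independent, with laws $(t_J\mu)^*$ for
some numbers $t_J\ge0$.
\end{lem}

\begin{proof}
Identify $X$ with $[0,\infty)$ and fix $s>0$. The random vectors
\[
Z_i=\bigl(\nu_J([is,(i+1)s))\bigr)_J,\qquad i\ge0,
\]
form an exchangeable sequence. The almost sure limit $\Theta$ of their
empirical distributions is unchanged by any automorphism which is the identity
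outside a bounded interval. Such automorphisms are dense in $\Aut(X,\mu)$.
Moreover, this group acts continuously on $L^2(\rho)$, because
$\mathbb E|\nu_i(SA)-\nu_i(A)|\le\mu(SA\triangle A)$. So $\Theta$ is
invariant, hence constant. By de Finetti's theorem, the $Z_i$ are independent
and identically distributed.

As $s$ is arbitrary, the right-continuous process
$t\mapsto(\nu_J([0,t]))_J$ has stationary independent increments. Its paths
are piecewise constant, and each jump is a vector of the standard basis. It is
therefore a compound Poisson process whose coordinates are independent Poisson
processes.
\end{proof}

\section{Poisson suspensions of group actions}

Let $\Gamma$ act on $(X,\mu)$ by measure preserving transformations. The
induced action on $(X^*,\mu^*)$ is the \emph{Poisson suspension} of this
\emph{base}. We introduce two properties of the base. The first will control
factors and joinings, and the second will produce entropy. Both are unchanged
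when $\mu$ is multiplied by a positive constant.

\subsection{Averaging operators}

For a non-empty finite set $I\subset\Gamma$, let
\[
A_I=\frac1{|I|}\sum_{u\in I}u\in\mathbb C\Gamma,
\qquad\text{so that}\qquad A_I^*=A_{I^{-1}}.
\]
Let $\lambda$ be the regular representation of $\Gamma$. A unitary
representation $\pi$ is \emph{tempered} if $\|\pi(A)\|\le\|\lambda(A)\|$ for
all $A\in\mathbb C\Gamma$.

\begin{defn}
The base has \emph{property AV} (for ``averaging'') if there are dense
subspaces $\mathcal D_k\subset L^2(X^k)$, $k\ge0$, for which the following
holds. For every $S\in\Aut(X,\mu)$ there exist finite sets
$I_n\subset\Gamma$ and positive numbers $q_n\to0$ such that, for all $k\ge0$
and $f\in\mathcal D_k$,
\[
q_n^{-k}A_{I_n}f\to Sf,\qquad
q_n^{-k}A_{I_n}^*f\to S^{-1}f,\qquad
q_n^{-k}\|\lambda(A_{I_n})\|\to0,
\]
the first two limits being in norm.
\end{defn}

The last condition, with $k=0$, implies that $\Gamma$ is non-amenable.

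\begin{prop}\label{prop:inter}
Assume property AV, and let $V$ be a bounded operator intertwining two unitary
representations of $\Gamma$.
\begin{enumerate}
\item If $V$ maps $L^2(X^k)$ to $L^2(X^l)$ and $k\ne l$, then $V=0$.
\item If $V$ maps a tensor representation to a tensor representation, then it
intertwines the whole group $\Aut(X,\mu)$.
\item If $V$ maps a tensor representation to a tempered representation of
$\Gamma$, then $V=0$.
\end{enumerate}
\end{prop}

\begin{proof}
First let $V:L^2(X^k)\to L^2(X^l)$. Passing to the adjoint if necessary, we
may assume $k\le l$. Fix $S$, and take $I_n$ and $q_n$ from the definition.
For $f\in\mathcal D_k$ and $f'\in\mathcal D_l$,
\[
\bigl\langle V(q_n^{-k}A_{I_n}f),f'\bigr\rangle
=q_n^{\,l-k}\bigl\langle Vf,\,q_n^{-l}A_{I_n}^*f'\bigr\rangle .
\]
In the limit we get $VS=0$ if $k<l$, and $VS=SV$ if $k=l$. This proves (1).
To obtain (2), embed both representations in direct sums of spaces $L^2(X^k)$,
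extend $V$ by zero on the orthogonal complement of its domain, and apply the
above to each block.

For (3), we may likewise assume that the domain is $L^2(X^k)$. Take
$S=\mathrm{Id}$. For $f\in\mathcal D_k$,
\[
\|Vf\|=\lim_n q_n^{-k}\|A_{I_n}Vf\|
\le\lim_n q_n^{-k}\|\lambda(A_{I_n})\|\,\|Vf\|=0. \qedhere
\]
\end{proof}

\subsection{The remote past}

\begin{defn}
The base has \emph{property RP} (for ``remote past'') if there are a total
order $\prec$ on $\Gamma$ and sets $X_1\subset X_2\subset\cdots$ of finite
measure, with union $X$, for which the following holds. For all $j$ and
$\eta>0$ there is a finite set $K\subset\Gamma$ such that, for every
$g\in\Gamma$,
\begin{equation}\label{eq:RP}
\mu\Bigl(X_j\cap\bigcup_{h\prec g,\ hg^{-1}\notin K}gh^{-1}X_j\Bigr)<\eta.
\end{equation}
\end{defn}

The order is not required to be invariant under translations.

\begin{prop}\label{prop:um}
If the base has property RP, then the suspension is uniformly mixing.
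\end{prop}

\begin{proof}
Write $d(\alpha,\beta)=H(\alpha|\beta)+H(\beta|\alpha)$. We have
$|H(\alpha^F)-H(\beta^F)|\le|F|\,d(\alpha,\beta)$, and the $\sigma$-algebras
$\mathcal F_{X_j}$ increase to the full $\sigma$-algebra. So it is enough to
treat a partition $\alpha$ which is $\mathcal F_{X_j}$-measurable for some
$j$. We view partitions as maps into a finite set.

Let $\varepsilon>0$. By Fano's inequality there is $\eta>0$ such that
$d(\alpha,\beta)<\varepsilon$ whenever $\beta$ takes values in the same finite
set and $\mu^*(\alpha\ne\beta)<\eta$. Suppose that $\mu(W\cap X_j)<\eta$, and
define $\beta(\nu)=\alpha(\nu|_{X\setminus W})$. Then $\beta$ is independent
of $\mathcal F_W$. It agrees with $\alpha$ unless $N(W\cap X_j)\ge1$, an event
of probability less than $\eta$. Hence
\begin{equation}\label{eq:cond}
H(\alpha|\mathcal F_W)\ge H(\beta)-H(\beta|\alpha)
\ge H(\alpha)-\varepsilon.
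\end{equation}

Now take $K$ as in \eqref{eq:RP}, and let $F$ be finite and $K$-separated. For
$g\in F$, let $W_g$ be the union of the sets $gh^{-1}X_j$ with $h\in F$ and
$h\prec g$. Then $\mu(W_g\cap X_j)<\eta$, and the corresponding partitions
$gh^{-1}\alpha$ are $\mathcal F_{W_g}$-measurable. The chain rule and
\eqref{eq:cond} give
\begin{align*}
H(\alpha^F)
&=\sum_{g\in F}H\Bigl(\alpha\Bigm|\bigvee_{h\in F,\ h\prec g}gh^{-1}\alpha\Bigr)\\
&\ge\sum_{g\in F}H(\alpha|\mathcal F_{W_g})
\ge\bigl(H(\alpha)-\varepsilon\bigr)|F|. \qedhere
\end{align*}
\end{proof}

\section{Prime suspensions with infinite naive entropy}

In this section, $\Gamma$ is a countably infinite torsion-free group, and its
action on $(X,\mu)$ has properties AV and RP. Section~5 shows that such
actions exist.

We shall use twice the fact that a mixing action of $\Gamma$ on a non-trivial
probability space is essentially free. Indeed, each $g\ne e$ has infinite
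order, so it acts as a mixing transformation. Its set of fixed points is
therefore null or conull, and the identity is not mixing.

\subsection{Main result}

\begin{thm}\label{thm:main}
The Poisson suspension is essentially free, uniformly mixing and prime. Every
finite partition $\alpha$ with $H(\alpha)>0$ satisfies
$h^{\mathrm{nv}}(\alpha)>0$, and the naive entropy of the action is infinite.
\end{thm}

\begin{proof}
Uniform mixing is Proposition~\ref{prop:um}, and freeness follows from it.

Let $H(\alpha)>0$, and apply uniform mixing with $\varepsilon=H(\alpha)/2$. We
may take $K$ symmetric and containing $e$. If $F$ is any finite set and $F'$
is a maximal $K$-separated subset of $F$, then $F\subset KF'$. Therefore
\[
H(\alpha^F)\ge H(\alpha^{F'})\ge\frac{H(\alpha)}{2|K|}\,|F|.
\]
So $h^{\mathrm{nv}}(\alpha)>0$. As $\Gamma$ is non-amenable, the naive entropy
of the action is infinite.

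Let $\mathcal C$ be an invariant sub-$\sigma$-algebra, and let $\Phi$ be the
conditional expectation onto it. Then $\Phi$ commutes with $\Gamma$, so it
preserves each chaos by Proposition~\ref{prop:inter}(1). By
Proposition~\ref{prop:inter}(2) and Lemma~\ref{lem:scalar}, its restriction to
$H^1$ is a scalar, which must be $0$ or $1$. If the scalar is $0$, then
$\mathcal C$ is trivial by Theorem~\ref{thm:PR}. If it is $1$, then $N(A)$ is
$\mathcal C$-measurable whenever $\mu(A)<\infty$, and $\mathcal C$ is the full
$\sigma$-algebra.
\end{proof}

\subsection{Isomorphisms and self-joinings}

Theorem~\ref{thm:main} applies to every intensity $t\mu$ with $t>0$. The
resulting actions are all different.

\begin{prop}\label{prop:iso}
Let $s,t>0$, and let $\theta$ be an isomorphism from the suspension
$(X^*,(s\mu)^*)$ to the suspension $(X^*,(t\mu)^*)$. Then $s=t$ and $\theta$
is the identity. In particular, these actions have trivial centralizer.
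\end{prop}

\begin{proof}
By Proposition~\ref{prop:inter} and Lemma~\ref{lem:scalar}, the operator
$F\mapsto F\circ\theta$ maps the first chaos to the first chaos and acts there
as a scalar $c$. Thus
\[
\bigl(N(A)-t\mu(A)\bigr)\circ\theta=c\,\bigl(N(A)-s\mu(A)\bigr)
\]
whenever $\mu(A)<\infty$. The second and third central moments of a Poisson
variable both equal its mean, so $t=c^2s=c^3s$. Hence $c=1$ and $s=t$, and
$\theta$ preserves every $N(A)$.
\end{proof}

\begin{prop}\label{prop:joinings}
Every ergodic self-joining $\rho$ of finite order of the suspension is
invariant under $\Aut(X,\mu)$. It is isomorphic, equivariantly for this group,
to a finite product of spaces $(X^*,(t_J\mu)^*)$. In particular, $\rho$ is
mixing and $L^2(\rho)$ is a tensor representation.
\end{prop}

\begin{proof}
Suppose that $\rho$ is invariant under $\Aut(X,\mu)$. Being ergodic for
$\Gamma$, it is ergodic for $\Aut(X,\mu)$, and the other assertions follow
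from Lemma~\ref{lem:finetti} and Proposition~\ref{prop:um}.

We prove invariance by induction on the order $n$, the case $n=1$ being clear.
Let $\rho'$ be the marginal of $\rho$ on the first $n-1$ coordinates. It is an
ergodic self-joining. By induction it is invariant under $\Aut(X,\mu)$, and
$L^2(\rho')$ is a tensor representation. The operator
\[
V:L^2(\mu^*)\to L^2(\rho'),\qquad
VF=\mathbb E_\rho\bigl[F(\nu_n)\mid\nu_1,\dots,\nu_{n-1}\bigr],
\]
is bounded and intertwines $\Gamma$. By Proposition~\ref{prop:inter}(2), it
intertwines $\Aut(X,\mu)$. Since
$\int F'\otimes F\,d\rho=\int F'\cdot VF\,d\rho'$ for bounded $F$ and $F'$,
the measure $\rho$ is invariant.
\end{proof}

\subsection{Disjointness}

Call a probability preserving action \emph{tempered} if its Koopman
representation on the functions of mean zero is tempered. Bernoulli shifts are
tempered. Since $\Gamma$ is non-amenable, tempered actions are ergodic.

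\begin{thm}\label{thm:disjoint}
Every self-joining of the suspension is disjoint from every tempered action.
Every factor of every self-joining has zero Rokhlin entropy.
\end{thm}

\begin{proof}
Let $(Z,\zeta)$ be a tempered action, and consider a joining of $Z$ with a
self-joining $\rho$. Assume first that $\rho$ is ergodic and of finite order.
The operator $F\mapsto\mathbb E[F\mid Z]-\mathbb E[F]$ intertwines
$L^2(\rho)$ with a tempered representation. It vanishes by
Propositions~\ref{prop:joinings} and~\ref{prop:inter}(3), so the joining is
$\rho\otimes\zeta$. Applying this to finite marginals gives the same
conclusion when $\rho$ is ergodic of infinite order. In general, since the
suspension and $Z$ are ergodic, almost every ergodic component of our joining
is a joining of $(Z,\zeta)$ with an ergodic self-joining. Each such component
is a product with $\zeta$, and so is their integral.

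An ergodic self-joining is mixing, by Proposition~\ref{prop:joinings} applied
to its finite marginals. Hence its non-trivial factors are free and ergodic.
By the first part, they have no non-trivial Bernoulli factor, and Seward's
theorem shows that their Rokhlin entropy is zero. Finally, the ergodic
components of a factor of an arbitrary self-joining are factors of ergodic
self-joinings. The ergodic decomposition formula of \cite{AS} completes the
proof.
\end{proof}

\section{Examples}

Let $G$ be the free group on $a$ and $b$. Its elements are identified with
reduced words $g=s_\ell\cdots s_1$, read from right to left, and we write
$|g|=\ell$. We build the base by a form of cutting and stacking. At each stage
we join the current tower to itself by many long bridges, and keep each bridge
with a small probability. The large number of bridges gives property AV. Their
length and the small probability give property RP.

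\subsection{Towers and bridges}\label{sec:step}

A \emph{tower} is a standard Borel space $C$ with a finite non-atomic measure
and two measure preserving partial Borel bijections, called $a$ and $b$. We
denote the measures of all towers by $\mu$. We view $C$ as a graph, with
labelled edges $x\to ax$ and $x\to bx$. A subset of finite measure of a tower,
or of a measure preserving $G$-space, is a tower with the induced edges.

The \emph{path of $g=s_\ell\cdots s_1$ from $x$} is the sequence
$x,\,s_1x,\,s_2s_1x,\dots,gx$, provided that all its terms are defined. Paths
are always labelled by reduced words. Put
\[
r_C(\ell)=\max_{|g|=\ell}\ \mu\{x\in C:\text{the path of $g$ from $x$ is
defined in }C\}.
\]
We call $C$ \emph{admissible} if $r_C(\ell)\to0$ and if, for some $p\ge2$, the
path of $a^{p-1}$ is nowhere defined.

Every tower $C$ is an induced subgraph of a measure preserving $G$-space
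$\widehat C$, obtained by attaching a branch of the Cayley tree in place of
each missing edge. Explicitly, we add the pairs $(x,w)$, where $x\in C$ and
$w\ne e$ is a word whose rightmost letter is undefined at $x$. They carry the
product of $\mu$ with counting measure. For a letter $s$ undefined at $x$ we
set $sx=(x,s)$, and we set $s(x,w)=(x,sw)$, with the convention $(x,e)=x$.

The \emph{depth} of $(x,w)$ is $|w|$. At a point of positive depth, one edge
decreases the depth and the other three increase it. Consequently:
\begin{itemize}
\item[$(*)$] a path in $\widehat C$ consists of steps which decrease the
depth, followed by steps inside $C$, followed by steps which increase the
depth. Any of the three parts may be empty.
\end{itemize}

Let $C$ be admissible, with $p$ as above. Given $S\in\Aut(C,\mu)$, a number
$0<q<1$ and integers $n,M\ge2$, we define a new tower $C^+$ in three steps.

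\smallskip
\emph{Gates.} Let $B\subset\widehat C$ be the union of the points of depth at
most $1$ and of the sets $a^kC$, $0\le k\le pn$. If $x\in C$ and $k\ge p$,
then $a^kx$ has the form $(x',a^l)$ with $l\ge2$. So the sets $a^{pi}C$,
$0\le i\le n$, are pairwise disjoint. We call the points of $a^{pi}C$,
$1\le i\le n$, \emph{gates}. In the tower $B$, neither $b$ nor $b^{-1}$ is
defined at a gate. Note that $B$ does not depend on $M$.

\smallskip
\emph{Bridges.} Let $B'$ be the disjoint union of $B$ and
$C\times\{1,\dots,n\}\times\{1,\dots,M-1\}$, with counting measure on the
finite factors. For $x\in C$ and $1\le i\le n$, add the $b$-edges
\[
a^{pi}x\to(x,i,1)\to\cdots\to(x,i,M-1)\to a^{pi}Sx.
\]
This path of length $M$ is a \emph{bridge}, and the points $(x,i,t)$ are its
\emph{inner points}. The map $b$ remains a measure preserving partial
bijection, so $B'$ is a tower.

\smallskip
\emph{Percolation.} Let $\Omega=\{0,1\}^G$ be the Bernoulli shift in which
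each coordinate equals $1$ with probability $q$, and put
$c(\omega)=\omega(e)$. The variables $c(h\omega)$, $h\in G$, are independent.
Make $B'\times\Omega$ a tower by setting $s(y,\omega)=(sy,s\omega)$ whenever
$sy$ is defined. Bridges of $B'$ lift to bridges of $B'\times\Omega$. A lifted
bridge is \emph{open} if $c(\omega)=1$ at its first inner point
$((x,i,1),\omega)$. We define $C^+\subset B'\times\Omega$ as the union of
$B\times\Omega$ and the inner points of the open bridges.

\begin{lem}\label{lem:adm}
The towers $B$ and $C^+$ are admissible.
\end{lem}

\begin{proof}
Points of $B$ have depth at most $pn$. By $(*)$, a path of length $\ell>2pn$
in $B$ lies in $C$ between the times $pn$ and $\ell-pn$. Hence
$r_B(\ell)\le r_C(\ell-2pn)$, and the $a$-paths in $B$ have bounded length. So
$B$ is admissible. Bridges contain no $a$-edges, so it remains to prove that
$r_{C^+}(\ell)\to0$.

Fix $g=s_\ell\cdots s_1$ and $t\ge1$. Suppose that the path of $g$ from $y$ is
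defined in $B'$ and makes at least $t$ complete crossings of bridges, in
either direction. Each crossing visits the first inner point of its bridge at
some time $\tau$, and different crossings give different times. The lift of
the path from $(y,\omega)$ lies in $C^+$ only if
$c(s_\tau\cdots s_1\omega)=1$ at all these times. The elements
$s_\tau\cdots s_1$ are distinct, so this has probability at most $q^t$. Such
paths therefore contribute at most $q^t\mu(B')$.

A path making fewer than $t$ complete crossings visits inner points during at
most $t+1$ intervals of time, each containing fewer than $M$ instants. Put
$\ell'=\lfloor\ell/(2t+3)\rfloor$ and assume $\ell'\ge M$. Consider the first
$2t+3$ consecutive subpaths of length $\ell'$. Each of the intervals meets at
most two of them, so one subpath lies in $B\times\Omega$. As edges preserve
the measure, we obtain
\[
r_{C^+}(\ell)\le q^t\mu(B')+(2t+3)\,r_B(\ell').
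\]
Let $\ell\to\infty$, and then $t\to\infty$.
\end{proof}

\subsection{The base}

Start from $C_1=[0,1]$ with no edges. Given the admissible tower $C_j$, choose
$p_j$ as in the definition of admissibility, and put
\[
q_j=2^{-j},\qquad n_j=q_j^{-2j}.
\]
This determines $B_j$. By Lemma~\ref{lem:adm}, we can choose an even integer
$M_j\ge2$ such that
\begin{equation}\label{eq:M}
r_{B_j}(M_j/2)\le2^{-j}
\quad\text{and, if }j\ge2,\quad
M_j>2M_{j-1}+3p_{j-1}n_{j-1}.
\end{equation}
With an automorphism $S_j$ of $C_j$, specified below, the construction of
Section~\ref{sec:step} gives a Bernoulli shift $\Omega_j$ and an admissible
tower $C_{j+1}=C_j^+$. Set
\[
X_j=C_j\times\prod_{i\ge j}\Omega_i,\qquad
Y_j=B_j\times\prod_{i\ge j}\Omega_i,
\]
with $a$ and $b$ acting diagonally. The inclusions
$C_j\times\Omega_j\subset B_j\times\Omega_j\subset C_{j+1}$ give measure
preserving inclusions of induced subgraphs
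\[
X_j\subset Y_j\subset X_{j+1}.
\]
The set $X_{j+1}\setminus Y_j$ consists of the inner points of the open
bridges of stage $j$.

In $Y_j$, all four letters are defined at every point of $X_j$. Hence $G$ acts
on $X=\bigcup_jX_j$ and preserves its measure $\mu$. This measure is
non-atomic and $\sigma$-finite. It is infinite because
$\mu(X_{j+1})\ge2\mu(X_j)$.

A function on $X^k$ is \emph{of level $j$} if it vanishes outside $X_j^k$ and
depends only on the $C_j$-coordinates. We use the same term for sets. A
function of level $j$ is of level $m$ for all $m\ge j$. The square integrable
functions of finite level form a dense subspace $\mathcal D_k$ of $L^2(X^k)$.

We now specify the $S_j$. An automorphism $T$ of $C_j$ extends to $C_{j+1}$,
as $T\times\mathrm{Id}$ on $C_j\times\Omega_j$ and as the identity elsewhere.
Iterating, we get a continuous embedding of $\Aut(C_j,\mu)$ in $\Aut(X,\mu)$.
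The union of these subgroups is dense. Indeed, let $S\in\Aut(X,\mu)$ and let
$E_1,\dots,E_k$ be disjoint sets of finite measure. For large $j$, we can
approximate the families $(E_i)$ and $(SE_i)$ by two families of disjoint sets
of level $j$, with matching measures. Some automorphism of $C_j$ maps the
first family to the second.

When $C_j$ is built, choose a dense sequence $(T_{j,l})_{l\ge1}$ in
$\Aut(C_j,\mu)$. Fix in advance a map $j\mapsto(i(j),l(j))$, with $i(j)\le j$,
which takes each pair of positive integers as a value infinitely often. Let
$S_j$ be the extension of $T_{i(j),l(j)}$ to $C_j$. Then every element of
$\Aut(X,\mu)$ is the limit of a subsequence of $(S_j)$.

\subsection{Properties}

\begin{lem}\label{lem:path}
Let $\gamma$ be a path in $X$ which has both ends in $X_j$ but is not
contained in $X_j$. Let $m\ge j$ be the least integer with
$\gamma\subset X_{m+1}$. Then $\gamma$ has length at least $M_m$.
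\end{lem}

\begin{proof}
The path has both ends in $X_m$ and is not contained in $X_m$. By $(*)$, it
is not contained in $Y_m$ either. So it visits an inner point of a bridge of
stage $m$. In $X_{m+1}$, the only edges at such a point are the two edges of
its bridge. As $\gamma$ does not backtrack and its ends are not inner points,
it crosses the whole bridge.
\end{proof}

Let $G_0$ be the normal closure of $b$ in $G$. It is freely generated by the
elements $a^{-i}ba^i$, $i\in\mathbb Z$, and $G/G_0\cong\mathbb Z$.

\begin{prop}\label{prop:AV}
If $G_0\subset\Gamma\subset G$, then the action of $\Gamma$ on $(X,\mu)$ has
property AV.
\end{prop}

\begin{proof}
Fix $j$, and write $p,q,n,M$ for $p_j,q_j,n_j,M_j$. Put
\[
u_i=a^{-pi}b^Ma^{pi}\in G_0,\qquad I_j=\{u_1,\dots,u_n\}.
\]
We claim that, for $k\ge1$ and $f\in L^2(X^k)$ of level $j$,
\begin{equation}\label{eq:est}
\|A_{I_j}f-q^kS_jf\|\le\frac{2\|f\|}{\sqrt n},\qquad
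\|A_{I_j}^*f-q^kS_j^{-1}f\|\le\frac{2\|f\|}{\sqrt n}.
\end{equation}

Write the points of $X_j$ as $z=(x,\omega,\omega')$, with $x\in C_j$,
$\omega\in\Omega_j$ and $\omega'\in\prod_{i>j}\Omega_i$. Define
\[
O_i=\{z\in X_j:c(ba^{pi}\omega)=1\},\qquad
O_i'=\{z\in X_j:c(b^{1-M}a^{pi}\omega)=1\}.
\]
Thus $z\in O_i$ when the bridge starting at the gate $a^{pi}z$ is open, and
$z\in O_i'$ when the bridge ending there is open. For $z\in O_i$ we have
$u_iz=(S_jx,u_i\omega,u_i\omega')$, and $u_i$ maps $O_i$ onto $O_i'$.

Next we show that, for $z,z'\in X_j$ and $i\ne l$,
\begin{equation}\label{eq:coll}
u_iz=u_lz'\ \Rightarrow\ z\in O_i,\qquad
u_i^{-1}z=u_l^{-1}z'\ \Rightarrow\ z\in O_i'.
\end{equation}
The reduced word
\[
u_l^{-1}u_i=a^{-pl}b^{-M}a^{p(l-i)}b^Ma^{pi}
\]
has length at most $2M+3pn$. By \eqref{eq:M}, this is less than $M_m$ for all
$m\ge j+1$. If the word maps $z$ to $z'$, then Lemma~\ref{lem:path}, applied
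to $X_{j+1}$, shows that its path from $z$ lies in $X_{j+1}$. In particular
$ba^{pi}z\in X_{j+1}$, which means that $z\in O_i$. The second implication is
proved in the same way, using $u_lu_i^{-1}$.

Let $\chi_i$ and $\chi_i'$ be the indicator functions of $(O_i)^k$ and
$(O_i')^k$. Then $u_i(\chi_if)=\chi_i'\,S_jf$, and so
\[
n\,(A_{I_j}f-q^kS_jf)
=\sum_{i=1}^n(\chi_i'-q^k)\,S_jf+\sum_{i=1}^nu_i\bigl((1-\chi_i)f\bigr).
\]
Given the $C_j$-coordinates of a point of $X_j^k$, the value of $S_jf$ is
fixed, while the $\chi_i'$ are independent with mean $q^k$. So the first sum
has squared norm at most $n\|f\|^2$. By \eqref{eq:coll}, the terms of the
second sum have pairwise disjoint supports, so it satisfies the same bound.
This proves the first inequality in \eqref{eq:est}. The second follows on
replacing $u_i$ and $S_j$ by their inverses and exchanging $O_i$ with $O_i'$.

The elements $u_1,\dots,u_n$ freely generate a free subgroup of $\Gamma$. For
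such elements, the formula of Akemann and Ostrand \cite{AO} gives
$\|\lambda(u_1+\dots+u_n)\|=2\sqrt{n-1}$. Hence
\begin{equation}\label{eq:reg}
\|\lambda(A_{I_j})\|\le2/\sqrt{n_j}.
\end{equation}

For fixed $k$, we have $q_j^{-k}/\sqrt{n_j}=q_j^{\,j-k}\to0$. Given
$S\in\Aut(X,\mu)$, let $j\to\infty$ along a subsequence for which $S_j\to S$.
Then \eqref{eq:est} and \eqref{eq:reg} give the three limits required by
property AV. For $k=0$, the first two limits are trivial.
\end{proof}

\begin{prop}\label{prop:RP}
The action of $G$ on $(X,\mu)$ has property RP, and so does its restriction to
any subgroup.
\end{prop}

\begin{proof}
The property passes to subgroups by restricting the order, so we consider $G$.
Choose a total order for which $h\prec g$ implies $|h|\le|g|$. Fix $j$, an
integer $J\ge j$ and an integer $\ell\ge1$, and let $K=\{w:|w|<2\ell\}$. Fix
$g\in G$. For $x\in X_j$, let $\xi(x)$ be the path of $g^{-1}$ from $x$.

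Suppose that $x$ belongs to the set in \eqref{eq:RP}. Then $wx\in X_j$ for
some $w=hg^{-1}$ with $|h|\le|g|$ and $|w|\ge2\ell$. In reducing the product
$hg^{-1}$, the same number of letters is cancelled from both factors, so at
least half of the letters of $w$ come from $g^{-1}$. Thus the path $\gamma$ of
$w$ from $x$ agrees with $\xi(x)$ during its first $\lceil|w|/2\rceil$ steps.
Apply Lemma~\ref{lem:path} to $X_J$. Either $\gamma\subset X_J$, or
$\gamma\subset X_{m+1}$ and $|w|\ge M_m$ for some $m\ge J$. Hence one of the
following events occurs, none of which refers to $h$:
\begin{enumerate}
\item[(i)] $|g|\ge\ell$, and the first $\ell$ steps of $\xi(x)$ lie in $X_J$;
\item[(ii)] for some $m\ge J$, we have $|g|\ge M_m/2$, and the first $M_m/2$
steps of $\xi(x)$ lie in $Y_m$;
\item[(iii)] for some $m\ge J$, the path $\xi(x)$ leaves $Y_m$, and its first
step out of $Y_m$ enters an open bridge of stage $m$.
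\end{enumerate}

Event (i) has measure at most $r_{C_J}(\ell)$. For a given $m$, event (ii) has
measure at most $r_{B_m}(M_m/2)\le2^{-m}$.

For (iii), fix $m$ and condition on the $C_m$-coordinate of $x$. This
coordinate determines whether $x\in X_j$, since $X_j$ is of level $m$. It also
determines whether and when $\xi(x)$ first leaves $Y_m$, and whether the
exiting step is along a bridge of $B_m'$. If it is, the lifted bridge is open
exactly when $c(v\omega)=1$, where $\omega$ is the $\Omega_m$-coordinate of
$x$ and $v\in G$ is determined by the conditioning. This has probability
$q_m$. So, for a given $m$, event (iii) has measure at most $2^{-m}\mu(X_j)$.

Altogether, the measure in \eqref{eq:RP} is at most
\[
r_{C_J}(\ell)+2^{1-J}\bigl(1+\mu(X_j)\bigr).
\]
This bound does not depend on $g$. It is less than $\eta$ if we choose first
$J$ and then $\ell$ large enough.
\end{proof}

\subsection{Poisson suspensions over this base}

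\begin{thm}\label{thm:free}
Let $\Gamma$ be a free group of rank $2\le d\le\infty$. There are continuum
many pairwise non-isomorphic, essentially free, probability preserving actions
of $\Gamma$, each with the following properties.
\begin{enumerate}
\item It is uniformly mixing, every non-trivial finite partition has positive
naive entropy, and the naive entropy of the action is infinite.
\item It is prime and has trivial centralizer.
\item Its Koopman representation has no non-zero tempered subrepresentation.
\item All its self-joinings are disjoint from all Bernoulli shifts, and all
their factors have zero Rokhlin entropy.
\end{enumerate}
In particular, these actions have no non-trivial Bernoulli factor. They
satisfy \textup{(Z1)}, \textup{(Z2)}, \textup{(Z3)} and \textup{(Z4)}, but not
\textup{(Z5)}.
\end{thm}

\begin{proof}
If $d$ is finite, realize $\Gamma$ as the subgroup of index $d-1$ in $G$ which
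contains $G_0$; it has rank $d$ by Schreier's formula. If $d=\infty$, take
$\Gamma=G_0$. By Propositions~\ref{prop:AV} and~\ref{prop:RP}, the results of
Section~4 apply to the suspensions $(X^*,(t\mu)^*)$, $t>0$.
Theorem~\ref{thm:main} and Proposition~\ref{prop:iso} give freeness, (1), (2)
and the non-isomorphism. Proposition~\ref{prop:inter}(3) gives (3), and
Theorem~\ref{thm:disjoint} gives (4). The last assertion follows from (1), (4)
and Bowen's implications \eqref{eq:chain}.
\end{proof}

\begin{rem}
Uniform mixing passes to cyclic subgroups, where it implies completely
positive entropy. So every $g\ne e$ acts as a K-automorphism, and has
Bernoulli factors and countable Lebesgue spectrum. By Theorem~\ref{thm:free},
neither property holds for the action of the whole group.
\end{rem}

\begin{rem}
We have separated zero naive entropy from each of the four other notions. We do
not know whether (Z1)--(Z4) are equivalent to one another, nor whether such a
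separation occurs for every non-amenable group.
\end{rem}

\end{document}
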